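\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\e}{\varepsilon}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\OCA}{\mathsf{OCA}}
\newcommand{\MA}{\mathsf{MA}_{\aleph_1}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
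\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Rigidity of central sequence algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, assuming $\mathsf{OCA}$ and $\mathsf{MA}_{\aleph_1}$, two separable primitive $\mathrm C^*$-algebras are stably isomorphic if and only if their central sequence algebras, formed along the Fr\'echet filter, are isomorphic. This converse to Kirchberg's stable invariance theorem covers all separable simple $\mathrm C^*$-algebras, nuclear or not. It is independent of $\mathsf{ZFC}$, since under the Continuum Hypothesis it fails for a pair of Kirchberg algebras.
\end{abstract}

\maketitle

\section{Introduction}

Central sequences go back to Murray and von Neumann, who used them to distinguish two $\mathrm{II}_1$ factors. Their norm analogues were first studied in connection with derivations and automorphisms of \cstar-algebras (\cite{AP,JPhillips}). They have since become a basic tool in the classification programme (\cite{Rordam}), and Kirchberg organised them in \cite{Kirchberg} into an invariant which also behaves well for nonunital algebras.

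\begin{definition}
Let $A$ be a separable \cstar-algebra. A bounded sequence $(x_n)$ in the multiplier algebra $M(A)$ is \emph{central} if $\norm{[x_n,a]}\to0$ for all $a\in A$. The \emph{central sequence algebra} $F(A)$ is the quotient of the \cstar-algebra of central sequences by the ideal of those satisfying $\norm{x_na}\to 0$ for all $a\in A$. If limits are taken along a free ultrafilter $\omega$, we speak of \emph{$\omega$-central} sequences and write $F_\omega(A)$.
\end{definition}

Multiplying by an approximate unit shows that every class contains a sequence in $A$. For unital $A$ we have $F(A)=A'\cap A_\infty$, where $A_\infty=\ell_\infty(A)/c_0(A)$. The following is proved in \cite[\S1]{Kirchberg} for $F_\omega$, and the argument applies equally to $F$: the inverse map is compression by $1\otimes e_{11}$. As usual, $\cK$ denotes the compact operators.

\begin{prop}\label{prop:stable}
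The map $(x_n)\mapsto (x_n\otimes 1)$ induces an isomorphism $F(A)\to F(A\otimes\cK)$. In particular, stably isomorphic separable \cstar-algebras have isomorphic central sequence algebras.
\end{prop}

We are interested in whether anything else is lost in passing from $A$ to $F(A)$. Interleaving sequences gives $F(A\oplus A)\cong F(A)$, so some indecomposability has to be assumed.

\begin{question}\label{Q}
Let $A$ and $B$ be separable simple \cstar-algebras such that $F(A)\cong F(B)$. Must $A$ and $B$ be stably isomorphic?
\end{question}

Central sequence algebras are known to detect several properties of $A$.
\begin{itemize}
\item For a strongly self-absorbing $D$, we have $A\cong A\otimes D$ if and only if $D$ embeds unitally into $F(A)$ (\cite{Kirchberg,TW}). For unital $A$, the recent \cite{OpenAI} shows that $\mathcal Z$-stability is equivalent to the absence of characters on $F_\omega(A)$.
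\item If $A$ is not of type I, then $F_\omega(A)$ is noncommutative (\cite{AK}). Commutativity and subhomogeneity of central sequence algebras were characterised in \cite{ES}; see also \cite{FH}.
\end{itemize}
These results do not recover the algebra itself. As far as we know, Question~\ref{Q} was open even for unital AF algebras.

Question~\ref{Q} belongs to the rigidity theory of massive quotients, surveyed in \cite{FGVV}. There the Continuum Hypothesis $\CH$ tends to produce many isomorphisms, while the Open Colouring Axiom $\OCA$ and Martin's Axiom $\MA$ tend to leave only the expected ones. On the $\CH$ side, Farah, Hart, R{\o}rdam and Tikuisis proved that $F(D)\cong D_\infty$ for every strongly self-absorbing $D$ (\cite{FHRT}). On the other side there are rigidity theorems for the Calkin algebra (\cite{FarahCalkin}), for coronas of separable \cstar-algebras (\cite{MV,VignatiQuotients}), and for Higson coronas (\cite{VignatiHigson}).

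The closest result to ours concerns the whole sequence algebra. Alekseev, Farah and Thom showed that, under $\OCA$ and Martin's Axiom, $A_\infty$ determines $A$ among unital Elliott-classifiable \cstar-algebras (\cite{AFT}). Their approach is based on Ulam stability, that is, on perturbing approximate $^*$-homomorphisms to exact ones. For von Neumann algebra targets this property is confined to nuclear \cstar-algebras (\cite{Roydor}).

We answer Question~\ref{Q} with no assumption of nuclearity, and for all \emph{primitive} algebras, those with a faithful irreducible representation.

\begin{theorem}\label{thm:main}
Assume $\OCA$ and $\MA$. Two separable primitive \cstar-algebras $A$ and $B$ are stably isomorphic if and only if $F(A)\cong F(B)$.
\end{theorem}

The next result shows that the answer to Question~\ref{Q} is independent of $\ZFC$. Let $P$ be the stable Kirchberg algebra in the UCT class with $K_0(P)=0$ and $K_1(P)=\mathbb Z$. It is not stably isomorphic to $\mathcal O_\infty$.

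\begin{theorem}\label{thm:CH}
Assume $\CH$. Then $F(\mathcal O_\infty)\cong F(P)$.
\end{theorem}

We also show that the isomorphism $F(D)\cong D_\infty$ of \cite{FHRT} cannot be obtained in $\ZFC$ (Corollary~\ref{cor:FHRT}).

The proof of Theorem~\ref{thm:main} has two parts. The first is carried out in $\ZFC$, and shows that an isomorphism $F_\omega(A)\to F_\omega(B)$ computed coordinate by coordinate is implemented by an imprimitivity bimodule. The coordinate maps are nonlinear, and they are only controlled on almost central elements. We use them to match pure states of $A$ with pure states of $B$, and to build an approximate intertwiner near each pure state. A distance formula then allows us to assemble these into exact intertwiners without accumulating errors. The second part shows that under $\OCA$ and $\MA$ every isomorphism $F(A)\to F(B)$ is, after reindexing, computed coordinate by coordinate. It uses the lifting theorem of De Bondt and Vignati (\cite{DV}) and a uniformisation technique from \cite[\S4]{VignatiHigson}.

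In \S\ref{S.trivial} we define trivial isomorphisms, and prove the distance formula and Theorem~\ref{thm:CH}. The two parts just described occupy \S\ref{S.product} and \S\ref{S.lift}.

\subsection{Set theoretic preliminaries}\label{ss.ST}
$\OCA$ (\cite{Todorcevic}) states the following. Let $\mathcal X$ be a separable metrizable space and let $K_0\subseteq[\mathcal X]^2$ be open, with complement $K_1$. Then either $\mathcal X$ has an uncountable $K_0$-homogeneous subset, or it is a countable union of $K_1$-homogeneous sets. Here $\cY$ is $K_i$-homogeneous if $[\cY]^2\subseteq K_i$. The conjunction of $\OCA$ and $\MA$ is consistent relative to $\ZFC$. Besides $\OCA$ itself and Theorem~\ref{thm:DV} below, we use two of its consequences.
\begin{itemize}
\item Every subset of $\N^\N$ of size $\aleph_1$ is bounded in the order $\leq^*$ of eventual domination (\cite[\S8]{Todorcevic}).
\item Every automorphism of $\ell_\infty/c_0$ is induced by a bijection between cofinite subsets of $\N$ (\cite{Velickovic}).
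\end{itemize}

\section{Trivial isomorphisms and a distance formula}\label{S.trivial}

From now on $A$ and $B$ are nonzero separable \cstar-algebras and $\omega$ is a free ultrafilter on $\N$. `For most $n$' means `for all $n$ in a set belonging to $\omega$'. We write $\tilde A$ for $A$ if $A$ is unital and for its unitisation otherwise, and $\tilde A_1$ for the unit ball of $\tilde A$. With $\tilde A_\omega$ denoting the norm ultrapower, let
\[
\cA=A'\cap\tilde A_\omega,\qquad\text{so that}\qquad F_\omega(A)=\cA/\{x\mid xA=0\}.
\]
The algebra $\cB$ is defined likewise. We often use the same letter for an element of $\cA$ and its class.

Fix a sequence $(a_i)_{i\geq1}$ dense in the self-adjoint contractions of $A$, and a strictly positive contraction $s_A\in A$. For $x,y\in\tilde A_1$ and $m\geq 0$ set
\begin{gather*}
\Delta(x)=\sum_{i\geq 1}2^{-i-1}\norm{[x,a_i]},\qquad C_m=\{x\in\tilde A_1\mid\Delta(x)\leq2^{-m}\},\\
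\rho(x,y)=\norm{(x-y)s_A}+\norm{s_A(x-y)}.
\end{gather*}
Note that $C_0=\tilde A_1$. A sequence $(x_n)$ in $\tilde A_1$ is central if and only if $\Delta(x_n)\to0$. In that case, a second sequence $(y_n)$ in $\tilde A_1$ is central with the same class if and only if $\rho(x_n,y_n)\to0$. The symbols $\Delta$ and $\rho$ are also used for $B$.

We shall use Kirchberg's \emph{$\e$-test} (\cite[Lemma A.1]{Kirchberg}). Let $X_n$ be sets and $f_n^k\colon X_n\to[0,\infty)$ be arbitrary functions. If any finitely many of the conditions $\lim_{n\to\omega}f_n^k(x_n)=0$, for $k\in\N$, can be met up to an arbitrarily small error by some $(x_n)\in\prod X_n$, then some $(x_n)$ meets all of them exactly. The next lemma is of the same nature.

\begin{lemma}\label{lem:uniform}
Let $f_n\colon(\tilde A_1)^k\to[0,\infty)$ be uniformly bounded functions.
\begin{enumerate}
\item If $\lim_nf_n(\bar x_n)=0$ for all $k$-tuples of central sequences, then $\lim_\omega f_n(\bar x_n)=0$ for all $k$-tuples of $\omega$-central sequences.
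\item If $\lim_\omega f_n(\bar x_n)=0$ for all $k$-tuples of $\omega$-central sequences, then for every $\e>0$ there is $m$ such that, for most $n$, $f_n\leq\e$ on $(C_m)^k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Given a counterexample along $\omega$, there is an infinite set along which the sequences are central and $f_n(\bar x_n)$ is bounded away from $0$. Replacing the remaining terms by $0$ gives a contradiction.

(2) Otherwise the decreasing sets $S_m=\{n\geq m\mid f_n\not\leq\e\text{ on }(C_m)^k\}$ all belong to $\omega$. For $n\in S_m\setminus S_{m+1}$ choose $\bar x_n\in(C_m)^k$ with $f_n(\bar x_n)>\e$. These sequences are $\omega$-central, a contradiction.
\end{proof}

A \emph{frame} for $A$ is a sequence $\pi=(\pi_n)$ of nonzero irreducible representations $\pi_n\colon A\to B(H_n)$. It gives a unital representation
\[
\pi\colon\tilde A_\omega\to\prod\nolimits_\omega B(H_n)\subseteq B(H_\pi),\qquad\text{where } H_\pi=\prod\nolimits_\omega H_n,
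\]
which is irreducible by Kadison's transitivity theorem. We omit $\pi$ and $\pi_n$ when no confusion can arise. The frame is \emph{faithful} if $\pi$ is injective on $A$. The algebra $F_\omega(A)$ acts on $H_\pi^0=\overline{\pi(A)H_\pi}$, and we let it act as $0$ on the orthogonal complement. A unit vector $\xi\in H_\pi^0$ is \emph{pure} if its vector state is pure on $A$.

If $\sigma$ is a frame for $B$ on the Hilbert spaces $K_n$, let
\[
\cE(\pi,\sigma)=\overline{\operatorname{span}}\Big\{\sigma(b)T\pi(a)\ \Big|\ a\in A,\ b\in B,\ T\in\prod\nolimits_\omega B(H_n,K_n)\Big\}.
\]

\begin{definition}\label{def:trivial}
An isomorphism $\Psi\colon F_\omega(A)\to F_\omega(B)$ is \emph{trivial} if there are faithful frames $\pi$ and $\sigma$ and a closed $B$--$A$ subbimodule $X\subseteq\cE(\pi,\sigma)$ such that
\[
\overline{\operatorname{span}}\,X^*X=\pi(A),\qquad\overline{\operatorname{span}}\,XX^*=\sigma(B),
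\]
and $Tx=\Psi(x)T$ for all $T\in X$ and $x\in F_\omega(A)$.
\end{definition}

Such an $X$ is an imprimitivity bimodule. Morita equivalent separable \cstar-algebras are stably isomorphic (\cite{BGR}), so we have the following.

\begin{prop}\label{prop:trivial}
If there is a trivial isomorphism $F_\omega(A)\to F_\omega(B)$, then $A\otimes\cK\cong B\otimes\cK$.\qed
\end{prop}

To find $X$, we need to recognise elements of $A$ by the fact that they commute with $F_\omega(A)$. We start with two lemmas.

\begin{lemma}\label{lem:states}
Let $H=\prod_\omega H_n$, let $E\subseteq\prod_\omega B(H_n)$ be a separable \cstar-subalgebra containing the identity, and let $\varphi$ be a state of $E$.
\begin{enumerate}
\item If $\varphi$ is pure, it is induced by a vector of $H$.
\item If $\varphi$ vanishes on $E\cap\cK(H)$, there is an orthonormal sequence in $H$ each term of which induces $\varphi$.
\end{enumerate}
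\end{lemma}
\begin{proof}
In both cases $\varphi$ is a weak$^*$ limit of vector states, by \cite[3.4.1]{Dixmier} and by Glimm's lemma \cite[11.2.1]{Dixmier} respectively. In (2), applying Glimm's lemma to $E+\cK(H)$ shows that the vectors can be taken orthogonal to any given finite set. Now apply the $\e$-test.
\end{proof}

Part (1) below is the usual convexity argument behind quasicentral approximate units (see \cite{Arveson,AP}).

\begin{lemma}\label{lem:density}
Let $\pi$ be a frame for $A$.
\begin{enumerate}
\item Let $E$ be a \cstar-algebra, $\cG\subseteq E$ finite, and $\e>0$. Every contraction in $E^{**}$ commuting with $\cG$ is a strong limit of contractions $x\in E$ such that $\norm{[x,a]}<\e$ for $a\in\cG$.
\item The image of the unit ball of $\cA$ is strongly dense in the unit ball of the commutant $\pi(A)'\subseteq B(H_\pi)$.
\item A unit vector $\xi\in H_\pi^0$ is pure if and only if its vector state is pure on $F_\omega(A)$.
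\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Kaplansky's theorem, the given element is the strong limit of contractions $x_\lambda\in E$. Then $([x_\lambda,a])_{a\in\cG}\to0$ weakly in $E^{\cG}$. By the Hahn--Banach theorem, every tail of the net has a convex combination with the required property.

(2) As $\pi$ is irreducible, $B(H_\pi)$ is a direct summand of $(\tilde A_\omega)^{**}$. Fix a contraction $y\in\pi(A)'$ and finitely many vectors. By (1) there are contractions in $\tilde A_\omega$ which almost agree with $y$ on these vectors and almost commute with any given finite subset of $A$. The $\e$-test gives a contraction in $\cA$ which agrees with $y$ on these vectors.

(3) The vector $\xi$ is pure if and only if the projection onto $\overline{A\xi}$ is minimal in $\pi(A)'$. This projection is the support of the vector state of $\xi$ on $\pi(A)'$. Hence it is minimal if and only if $\pi(A)'$ acts irreducibly on $\overline{\pi(A)'\xi}$. By (2), this means that $\cA$ acts irreducibly on $\overline{\cA\xi}$.
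\end{proof}

The following is a form of Voiculescu's double commutant theorem with a norm estimate. For related results see \cite{Arveson,Hadwin} and, in ultraproducts, \cite{FarahBicommutant}.

\begin{prop}\label{prop:distance}
Let $\pi$ be a frame for $A$, and let $T\in M_N(\cE(\pi,\pi))$. If $\norm{[T,x\otimes1_N]}\leq r$ for all contractions $x\in F_\omega(A)$, then
\[
\dist(T,M_N(\pi(A)))\leq4r.
\]
\end{prop}
\begin{proof}
Let $H=(H_\pi)^N$, $E=M_N(\pi(\tilde A))$ and $E_1=\mathrm C^*(E,T)$. By Lemma~\ref{lem:density}(2), $\norm{[T,y]}\leq r$ for all contractions $y\in E'$.

Let $f$ be a norm one functional on $E_1$ vanishing on $E+(E_1\cap\cK(H))$. By polar decomposition, $f=\ip{\,\cdot\,\xi}{\eta}$ for unit vectors $\xi,\eta$ in the GNS space of a state vanishing on $E_1\cap\cK(H)$. By Lemma~\ref{lem:states}(2) we may take $\xi,\eta\in H$. The projection $p\in E'$ onto $\overline{E\xi}$ satisfies $p\xi=\xi$ and $p\eta=0$, so $|f(T)|=|\ip{[T,p]\xi}{\eta}|\leq r$.

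Therefore, given $\e>0$, there are $a\in E$ and a finite rank operator $k$ with $\norm{T-a-k}\leq r+\e$. For all unitaries $u\in E'$ we get $\norm{k-uku^*}\leq3r+2\e$. Let $k_0$ be the element of least Hilbert--Schmidt norm in the Hilbert--Schmidt closed convex hull of these $uku^*$. Then $k_0$ is a compact operator in $E''$, and $\norm{T-a-k_0}\leq4r+3\e$.

We check that $k_0\in E$. Let $J=E\cap\cK(H)$, with approximate unit $(j_\lambda)$. If a unit vector $\eta$ is orthogonal to $JH$, Lemma~\ref{lem:states}(2) gives an orthonormal sequence $(\eta_i)$ inducing the same state as $\eta$ on $E$, and hence on $E''$. Thus $\norm{k_0\eta}=\norm{k_0\eta_i}\to0$. It follows that $k_0j_\lambda\to k_0$ in norm. Each $k_0j_\lambda$ lies in $E$, since $j_\lambda$ is compact and $k_0$ is the strong limit of a bounded net in $E$.

Hence $\dist(T,E)\leq4r$. Multiplying by an approximate unit of $M_N(A)$ completes the proof.
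\end{proof}

Part (2) of the next corollary says that hypercentral sequences in primitive algebras are trivial (compare \cite{JPhillips,FarahBicommutant}).

\begin{corollary}\label{cor:centre}
Suppose that $A$ is primitive.
\begin{enumerate}
\item Let $\pi$ be a faithful frame for $A$. If $z\in\prod_\omega B(H_n)$ satisfies $[z,a]=0$ and $[z,x]a=0$ for all $a\in A$ and $x\in\cA$, then $z$ acts as a scalar on $H_\pi^0$.
\item The centre of $F(A)$ is $\ell_\infty/c_0$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) By Proposition~\ref{prop:distance}, $z\pi(A)\subseteq\pi(A)$. So $z$ defines a central multiplier of $A$, which is a scalar by primitivity.

(2) Let $(z_n)$ be a sequence in $\tilde A_1$ representing a central element of $F(A)$. By Lemma~\ref{lem:uniform}(1), it represents a central element of $F_\omega(A)$. Apply (1) to the constant frame given by a faithful irreducible representation, which is injective on $\tilde A_\omega$. We find that $z_n$ converges strictly along $\omega$ to a scalar. This scalar is $\lim_\omega\varphi(z_n)$, where $\varphi$ is any fixed state of $A$. Since $\omega$ is arbitrary, $z_n-\varphi(z_n)\to0$ strictly.
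\end{proof}

We close the section with an isomorphism that does not come from a Morita equivalence. The use of approximately inner permutations of tensor factors is as in \cite{ER,FHRT}.

\begin{proof}[Proof of Theorem~\ref{thm:CH}]
We use the Kirchberg--Phillips theorem (\cite{NCPhillips}, \cite[Chapter 8]{Rordam}): stable UCT Kirchberg algebras are classified by $K$-theory, and their $KK$-trivial automorphisms are approximately inner. By the K\"unneth formula $P\otimes P\cong\mathcal O_\infty\otimes\cK$, so we may identify
\[
E:=(\mathcal O_\infty\otimes\cK)\otimes P=(P\otimes P)\otimes P.
\]
Let $\lambda$ be a cyclic permutation of the three copies of $P$. The ring $KK(E,E)$ is $\mathbb Z$ and $\lambda^3=\id$, so $\lambda$ is $KK$-trivial. Fix unitaries $u_m\in M(E)$ such that $\Ad u_m\circ\lambda\to\id$ pointwise.

Let $A=\mathcal O_\infty^{\otimes\N}\cong\mathcal O_\infty$ and $B=A\otimes\cK\otimes P\cong P$. Let $\iota\colon F(A)\to F(B)$ be the embedding induced by $x\mapsto x\otimes1\otimes1$. A sequence of automorphisms of $B$ converging pointwise to the identity induces an automorphism of $F(B)$. These form a group $\Gamma$.

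\begin{claim}\label{claim:back}
If $Z\subseteq F(A)$ is separable and $y\in F(B)$, there is $\theta\in\Gamma$ which fixes $\iota(Z)$ pointwise and satisfies $\theta(y)\in\iota(F(A))$.
\end{claim}
\begin{proof}
For each $k$ write $B=A_k\otimes E$, where $A_k$ is the tensor product of all the copies of $\mathcal O_\infty$ in $A$ except the $k$th. Let $j_k\colon E\to B$ be the corresponding embedding, and let $\theta_{k,m}=\id_{A_k}\otimes(\Ad u_m\circ\lambda)$. Then $\theta_{k,m}\to\id$ pointwise as $k,m\to\infty$.

By Proposition~\ref{prop:stable} we can represent $y$ by a central sequence $(y_n)$ of $A\otimes P$, with terms in $A\otimes1\otimes P$. After a perturbation, there are $k(n)\to\infty$ such that $y_n\in A_{k(n)}\otimes1\otimes1\otimes P$. We can also arrange that the elements of a countable dense subset of $Z$ have representatives with $x_n\in A_{k(n)}$ for all large $n$. Such $x_n$ are fixed by $\theta_{k(n),m}$ for every $m$. Let
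\[
y_n'=(\id_{A_{k(n)}}\otimes\lambda)(y_n)\in M(A\otimes\cK)\otimes1.
\]
Let $a\in A$ involve only finitely many tensor factors. Checking on elementary tensors gives $\norm{[y_n,aj_{k(n)}(e)]}\to0$ for all $e\in E$. Applying $\id\otimes\lambda$, we get
\begin{equation}\label{eq:comm}
\norm{[y_n',aj_{k(n)}(e)]}\to0\quad\text{for all }e\in E.
\end{equation}
For $e\in1\otimes\cK\otimes P$, the element $b=aj_k(e)$ does not depend on $k$, and such $b$ span a dense subspace of $B$. So $(y_n')$ is central, and its class lies in $\iota(F(A))$ by Proposition~\ref{prop:stable}. Using \eqref{eq:comm} for $e$ and for $u_m^*e$ gives $(\theta_{k(n),m}(y_n)-y_n')b\to0$ for each fixed $m$. The same then holds, for all $b\in B$, if $m=m(n)$ tends to infinity slowly enough. Let $\theta$ be induced by $(\theta_{k(n),m(n)})_n$.
\end{proof}

Consider the maps $\theta\iota\restriction Z$, for $\theta\in\Gamma$ and separable \cstar-subalgebras $Z\subseteq F(A)$. Any element of $F(A)$ can be added to the domain of such a map. Any $y\in F(B)$ can be added to its range: if $\theta'$ is given by Claim~\ref{claim:back} for $Z$ and $\theta^{-1}(y)$, use $\theta\theta'^{-1}\iota$. An increasing sequence of such maps, given by $(\theta^j_n)_n$ for $j\in\N$, has a common extension given by $(\theta_n^{j(n)})_n$, where $j(n)\to\infty$ slowly. Both $F(A)$ and $F(B)$ have cardinality $\aleph_1$, so a back-and-forth construction of length $\omega_1$ yields an isomorphism.
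\end{proof}

\section{Isomorphisms of product form}\label{S.product}

\begin{definition}\label{def:product}
An isomorphism $\Phi\colon F(A)\to F(B)$ is \emph{of product form} if there are maps $\alpha_n\colon\tilde A_1\to\tilde B_1$ and $\beta_n\colon\tilde B_1\to\tilde A_1$ with the following property. Whenever a central sequence $(x_n)$ in $\tilde A_1$ represents $x$, the sequence $(\alpha_n(x_n))$ is central and represents $\Phi(x)$, and likewise for $(\beta_n)$ and $\Phi^{-1}$. The definition for $F_\omega$ is the same, with $\omega$-central sequences.
\end{definition}

The maps $\alpha_n$ and $\beta_n$ need not be linear or continuous.

\begin{lemma}\label{lem:transfer}
If there is an isomorphism $F(A)\to F(B)$ of product form, the same maps $\alpha_n$ and $\beta_n$ give an isomorphism $F_\omega(A)\to F_\omega(B)$ of product form.
\end{lemma}
\begin{proof}
We need $(\alpha_n)$ and $(\beta_n)$ to induce well-defined, mutually inverse maps between the unit balls which preserve products, adjoints and absolutely convex combinations. Each of these requirements says that if $\Delta(x_n)$, $\Delta(y_n)$, and possibly $\rho(x_n,y_n)$, tend to $0$, then a certain bounded quantity $f_n(x_n,y_n)$ tends to $0$. The proof of Lemma~\ref{lem:uniform}(1) transfers any such statement from ordinary limits to limits along $\omega$.
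\end{proof}

Our goal is to show that isomorphisms of product form are trivial. The first tool spreads a small hereditary subalgebra of $A$ into almost central elements, where the maps $\alpha_n$ are under control. Related constructions appear in \cite{KOS,AK}.

If $\varphi$ is a pure state of a separable \cstar-algebra $D$, there are positive contractions $d_l\in D$ such that
\begin{equation}\label{eq:excise}
\varphi(d_l)=1,\qquad d_ld_{l+1}=d_{l+1},\qquad\norm{d_lad_l-\varphi(a)d_l^2}\to0\ \text{ for all }a\in D.
\end{equation}
Indeed, the excision theorem \cite[Proposition 2.2]{AAP} gives a sequence $(x_k)_{k\geq1}$ with the first and third properties. One then takes $d_l=f_l(\sum2^{-k}x_k)$ for suitable functions $f_l$ whose supports shrink to $\{1\}$.

\begin{lemma}\label{lem:spread}
Let $\varphi$ be a pure state of $A$, $m\in\N$ and $\gamma>0$. There are a positive contraction $d\in A$ with $\varphi(d)=1$, and $c_1,\dots,c_r\in\tilde A$, such that the map $\Lambda(x)=\sum_ic_ixc_i^*$ satisfies
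\[
\Lambda(x)\in C_m\qquad\text{and}\qquad\norm{\Lambda(x)\eta-x\eta}\leq\gamma
\]
for every contraction $x\in\overline{dAd}$, every representation of $A$ on a Hilbert space $K$, and every unit vector $\eta\in\overline{dK}$.
\end{lemma}
\begin{proof}
Let $\cG=\{a_1,\dots,a_{m+1}\}$. A contraction whose commutators with $\cG$ have norm at most $2^{-m}$ belongs to $C_m$.

Let $A$ act on the GNS space $H$ of $\varphi$, with cyclic vector $\xi$. By \cite{Arveson}, some convex combination $h$ of finite rank projections fixing $\xi$ satisfies $\norm{[a,h]}<2^{-m}$ for $a\in\cG$. Let $L$ be the span of $hH$ and the spaces $ahH$, for $a\in\cG$. Choose an orthonormal basis $\xi_1=\xi,\xi_2,\dots,\xi_r$ of $L$ with $h\xi_i=t_i\xi_i$. By transitivity there are $v_i\in\tilde A$ with $v_i\xi=\xi_i$ and $v_1=1$.

Take $(d_l)$ in $A$ as in \eqref{eq:excise}, and let $p_l\in A^{**}$ be the support projection of $d_l$. Since $d_{l-1}p_l=p_l$, we have $\norm{p_lap_l-\varphi(a)p_l}\to0$ for $a\in\tilde A$. In particular $\norm{ap_l}\to0$ if $a\xi=0$. Moreover the rows $W_l=(v_1p_l,\dots,v_rp_l)$ satisfy $\norm{W_l}\to1$, because $\varphi(v_i^*v_j)=\delta_{ij}$.

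Below, $x$ is a contraction in $\overline{d_lAd_l}$, and $o(1)$ tends to $0$ as $l\to\infty$, uniformly in $x$. For an operator $k$ on $L$ let
\[
\Lambda_k(x)=\sum_{i,j}\ip{k\xi_j}{\xi_i}v_ixv_j^*=W_l(k\otimes x)W_l^*,
\]
so that $\norm{\Lambda_k(x)}\leq\norm k+o(1)$. For $a\in\cG$ the operators $ah$ and $ha$ are supported on $L$, and $t_jav_j-\sum_i\ip{ah\xi_j}{\xi_i}v_i$ annihilates $\xi$ for every $j$. Hence $a\Lambda_h(x)=\Lambda_{ah}(x)+o(1)$. Taking adjoints, $\Lambda_h(x)a=\Lambda_{ha}(x)+o(1)$. Therefore
\[
\norm{[a,\Lambda_h(x)]}\leq\norm{[a,h]}+o(1).
\]
Finally $p_lv_j^*p_l=\delta_{1j}p_l+o(1)$ and $t_1=1$, so $\Lambda_h(x)p_l=x+o(1)$. Take $c_i=(t_i/(1+\gamma/2))^{1/2}v_i$, and $d=d_l$ for $l$ large.
\end{proof}

The second tool linearises maps between Hilbert spaces. The first half of its proof is a mean square approximation in the spirit of \cite{Kalton}. Hypothesis (ii) is what makes the approximation uniform.

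\begin{lemma}\label{lem:linear}
For every $\e>0$ there is $\gamma>0$ with the following property. Let $V$ and $K$ be Hilbert spaces, and let $U$ map the unit sphere of $V$ into the unit ball of $K$. Suppose that
\begin{enumerate}
\item[(i)] $|\ip{U\eta}{U\eta'}-\ip{\eta}{\eta'}|\leq\gamma$ for all unit vectors $\eta,\eta'\in V$;
\item[(ii)] for every unitary $g$ of a finite dimensional subspace $V_0\subseteq V$ there is a contraction $y_g\in B(K)$ such that $|\ip{y_gU\eta}{U\eta'}-\ip{g\eta}{\eta'}|\leq\gamma$ for all unit vectors $\eta,\eta'\in V_0$.
\end{enumerate}
Then there is a linear contraction $T\colon V\to K$ such that $\norm{T\eta-U\eta}\leq\e$ for all unit vectors $\eta\in V$.
\end{lemma}
\begin{proof}
Here $o(1)$ tends to $0$ with $\gamma$, uniformly in all other data. By weak operator compactness we may assume that $V$ is finite dimensional. Compose $U$ and $g\mapsto y_g$ with Borel maps of finite range which move points by at most $\gamma$. After replacing $\gamma$ by $4\gamma$, we may thus assume that both maps are Borel with finite range. Extend $U$ to $V$ by positive homogeneity.

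Let $G$ and $G'$ be independent centred Gaussian vectors in $V$ with the same unitarily invariant law, normalised by $\EE\norm G^2=1$. Let $U=\sum_{j\geq0}U_j$ be the expansion of $U$ into Hermite components of degree $j$, and let $w_j=\EE\norm{U_j(G)}^2$. Then $\sum w_j\leq1$. For $|t|\leq1$ and $G_t=tG+\sqrt{1-t^2}\,G'$, Mehler's formula gives $\EE\ip{U(G)}{U(G_t)}=\sum t^jw_j$. By (i),
\[
\Big|\sum\nolimits_jt^jw_j-t\Big|\leq\gamma.
\]
Subtracting the cases $t=1/2$ and $t=-1/2$, we get $w_1/2+(1-w_1)/8\geq1/2-\gamma$. Hence $\EE\norm{U(G)-U_1(G)}^2\leq1-w_1\leq3\gamma$. The map $U_1$ is real linear, and (i) gives $\norm{U(iv)-iU(v)}^2\leq2\gamma\norm v^2$. So the complex linear map $Lv=\frac12(U_1(v)-iU_1(iv))$ satisfies $\EE\norm{U(G)-LG}^2=o(1)$.

Let $\tau$ be the normalised trace on $B(V)$. For every unitary $g$, the vector $gG$ has the same law as $G$, so
\[
\tau(L^*Lg)=\EE\ip{LgG}{LG}=\EE\ip{U(gG)}{U(G)}+o(1)=\tau(g)+o(1).
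\]
It follows that $\tau(|L^*L-1|)=o(1)$. If $L=J|L|$ is the polar decomposition, then
\[
\EE\norm{LG-JG}^2\leq\tau((|L|-1)^2)\leq\tau(|L^*L-1|)=o(1).
\]
By homogeneity, $\int\ip{Jv}{Uv}\,dv=\EE\ip{JG}{U(G)}=1+o(1)$, where $dv$ is the uniform probability measure on the unit sphere.

Define the contraction $T=\int y_g^*Jg\,dg$, integrating against Haar measure on the unitary group of $V$. For every unit vector $\eta$, (ii) gives $\norm{y_gU\eta-U(g\eta)}^2\leq2\gamma$. Hence
\[
\ip{T\eta}{U\eta}=\int\ip{Jg\eta}{y_gU\eta}\,dg=\int\ip{Jv}{Uv}\,dv+o(1)=1+o(1).
\]
Both $T\eta$ and $U\eta$ lie in the unit ball, so $\norm{T\eta-U\eta}=o(1)$.
\end{proof}

\subsection{From product form to triviality}
The main result of this section is proved in $\ZFC$.

\begin{theorem}\label{thm:trivial}
If $A$ and $B$ are separable and primitive, every isomorphism $\Psi\colon F_\omega(A)\to F_\omega(B)$ of product form is trivial.
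\end{theorem}

Fix $A$, $B$ and $\Psi$ as in the statement, and $\alpha_n$, $\beta_n$ as in Definition~\ref{def:product}. Let $\pi$ and $\sigma$ be frames for $A$ and $B$. We say that pure vectors $\xi\in H_\pi$ and $\zeta\in H_\sigma$ \emph{match} if
\[
\ip{\Psi(x)\zeta}{\zeta}=\ip{x\xi}{\xi}\quad\text{for all }x\in F_\omega(A).
\]
Unit vectors are always represented by sequences of unit vectors. When objects are constructed for most $n$, they are chosen arbitrarily for the remaining $n$.

\begin{prop}\label{prop:match}
For every frame $\pi$ and every pure $\xi\in H_\pi$, there is a frame $\sigma$ for $B$ such that $\xi$ has a match in $H_\sigma$.
\end{prop}
\begin{proof}
Write $\xi=(\xi_n)$ and $s=s_B$. For a positive $x\in\cA$, the product $s\Psi(x)s$ is a well-defined positive element of $B_\omega$. There is $\delta>0$ such that $\norm{s\Psi(x)s}\geq4\delta$ for all positive contractions $x\in\cA$ with $\ip{x\xi}{\xi}\geq1/2$. Otherwise, since $\norm{s\Psi(x)s}=\lim_\omega\norm{s\alpha_n(x_n)s}$, the $\e$-test would give such an $x$ with $s\Psi(x)s=0$. Then $\Psi(x)=0$, contradicting injectivity.

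By Lemma~\ref{lem:uniform}(2) there is $m$ such that, for most $n$, the following hold for all $x,y\in C_m$.
\begin{enumerate}
\item[(a)] $\norm{\alpha_n(x)\alpha_n(y)s}\leq\norm{xy}+\delta$.
\item[(b)] If $0\leq x\leq y$, then $\re(s\alpha_n(x)s)\leq\re(s\alpha_n(y)s)+\delta$.
\item[(c)] If $x\geq0$ and $\ip{x\xi_n}{\xi_n}\geq1/2$, then $\re\psi(s\alpha_n(x)s)\geq3\delta$ for some state $\psi$ of $\tilde B$.
\end{enumerate}
(For (b) and (c), let $f_n$ vanish where the hypothesis fails.) Apply Lemma~\ref{lem:spread} to the state of $\xi$, to $m$, and to $\gamma=1/4$. We obtain $d$, $c_1,\dots,c_r$ and $\Lambda$. As $d\xi=\xi$, we can also write $\xi=(\xi_n')$ with $\xi_n'\in\overline{dH_n}$ for most $n$.

Fix such an $n$ for which (a)--(c) hold and $\norm{\xi_n-\xi_n'}\leq1/8$. The algebra $D=\overline{dAd}$ acts irreducibly on $\overline{dH_n}$, so $\xi_n'$ induces a pure state on $D$. Take $(d_l)$ in $D$ as in \eqref{eq:excise} for this state. Then $d_l\xi_n'=\xi_n'$, and excising $d_0a^*ad_0$ shows that $\norm{ad_l}\to\norm{a\xi_n'}$ for all $a\in\tilde A$. The elements $e_l=\Lambda(d_l)\in C_m$ are positive and decreasing. They satisfy $\ip{e_l\xi_n}{\xi_n}\geq1/2$ and
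\begin{equation}\label{eq:el}
\limsup_l\norm{xe_l}\leq\sum\nolimits_i\norm{c_i}\,\norm{xc_i\xi_n'}\quad\text{for all }x\in\tilde A.
\end{equation}

Let $b_l=\alpha_n(e_l)$. By (c) and (b), for each $l$ there is a state $\psi_l$ of $\tilde B$ such that $\re\psi_l(sb_ks)\geq2\delta$ for all $k\leq l$. A weak$^*$ cluster point of $(\psi_l)$ satisfies this for all $k$. By Choquet's theorem, it is the barycentre of a probability measure on the pure states of $\tilde B$. Fatou's lemma then yields a pure state $\psi$ with
\[
\limsup_l\re\psi(sb_ls)\geq2\delta.
\]
Let $\sigma_n$ be its GNS representation, which is nonzero on $B$, and let $\theta_n$ be the cyclic vector. The sequence $(b_ls\theta_n)_l$ has a weak cluster point $\eta_n$ with $\re\ip{\eta_n}{s\theta_n}\geq2\delta$. By (a) and \eqref{eq:el},
\begin{equation}\label{eq:dominate}
\norm{\alpha_n(x)\eta_n}\leq\delta+\sum\nolimits_i\norm{c_i}\,\norm{xc_i\xi_n'}\quad\text{for all }x\in C_m.
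\end{equation}

Let $\sigma=(\sigma_n)$, and let $\eta$ be the projection of $(\eta_n)$ onto $H_\sigma^0$. Since $(s\theta_n)\in H^0_\sigma$, we have $\norm\eta\geq2\delta$. Consider the left ideal $L=\{x\in F_\omega(A)\mid x\xi=0\}$. If $x\in L$ is a contraction, then $xc_i\xi=c_ix\xi=0$, and \eqref{eq:dominate} gives $\norm{\Psi(x)\eta}\leq\delta$. Let $q$ be the strong limit on $H_\sigma^0$ of an increasing approximate unit of $\Psi(L\cap L^*)$. Then $\norm{q\eta}\leq\delta$, so $(1-q)\eta$ is a nonzero vector annihilated by $\Psi(L)$. Let $\zeta$ be its normalisation.

The state $x\mapsto\ip{\Psi(x)\zeta}{\zeta}$ vanishes on $L+L^*$. The vector state of $\xi$ on $F_\omega(A)$ is pure by Lemma~\ref{lem:density}(3), so its kernel is $L+L^*$ (\cite[2.9.1]{Dixmier}). Hence the two states are equal. By Lemma~\ref{lem:density}(3) again, $\zeta$ is pure.
\end{proof}

So far $\sigma$ depends on $\xi$. Primitivity removes this dependence.

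\begin{prop}\label{prop:sameframe}
Let $\pi$ be a faithful frame for $A$ and let $\sigma$ be a frame for $B$. If some pure vector of $H_\pi$ has a match in $H_\sigma$, then every pure vector of $H_\pi$ does.
\end{prop}
\begin{proof}
Let $\xi$ match $\zeta\in H_\sigma$, and let $\xi'\in H_\pi$ be pure. By Proposition~\ref{prop:match}, $\xi'$ matches some $\zeta'\in H_{\sigma'}$. It suffices to show that $\sigma_n$ and $\sigma_n'$ are unitarily equivalent for most $n$, so suppose that they are inequivalent for most $n$.

For such $n$, apply Lemma~\ref{lem:density}(1) to the central cover of $\sigma_n$. We get a central sequence $(y_{n,l})_l$ in $\tilde B_1$ such that $y_{n,l}\zeta_n\to\zeta_n$ and $y_{n,l}\zeta_n'\to0$ as $l\to\infty$. Passing to a subsequence, we may assume that $\pi_n(\beta_n(y_{n,l}))$ converges weakly to some $z_n\in B(H_n)$. Let $z=(z_n)$.

Fix $a\in A$ and a contraction $x=(x_n)\in\cA$. Choose $l(n)$ so large that $y_n=y_{n,l(n)}$ and $w_n=\beta_n(y_n)$ make each of
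\begin{gather*}
\Delta(y_n),\quad\norm{[y_n,\alpha_n(x_n)]},\quad\norm{y_n\zeta_n-\zeta_n},\quad\norm{y_n\zeta_n'},\\
|\ip{(z_n-w_n)\xi_n}{\xi_n}|,\quad|\ip{(z_n-w_n)\xi_n'}{\xi_n'}|,\\
\norm{[z_n,a]}-\norm{[w_n,a]},\quad\norm{[z_n,x_n]a}-\norm{[w_n,x_n]a}
\end{gather*}
at most $2^{-n}$. For the last two we use that the norm is weakly lower semicontinuous. Then $y=(y_n)\in\cB$, and $w=(w_n)\in\cA$ represents $\Psi^{-1}(y)$. Hence $[w,a]=0$, $[w,x]a=0$, $\ip{w\xi}{\xi}=1$ and $\ip{w\xi'}{\xi'}=0$. The same four relations follow for $z$. Since $a$ and $x$ are arbitrary, this contradicts Corollary~\ref{cor:centre}(1).
\end{proof}

We measure how far $T\in\cE(\pi,\sigma)$ is from being an intertwiner by the continuous seminorm
\[
\kappa(T)=\sup\{\norm{Tx-\Psi(x)T}\mid x\in F_\omega(A),\ \norm x\leq1\}.
\]

\begin{prop}\label{prop:local}
If $\xi\in H_\pi$ matches $\zeta\in H_\sigma$ and $\e>0$, there is a contraction $S\in\cE(\pi,\sigma)$ such that $\kappa(S)\leq\e$ and $\norm{S\xi-\zeta}\leq\e$.
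\end{prop}
\begin{proof}
Let $\gamma>0$. As before, $o(1)$ tends to $0$ with $\gamma$, uniformly in all other data. By Lemma~\ref{lem:uniform}(2) there is $m$ such that, for most $n$ and all $x,y,z\in C_m$,
\begin{align*}
|\ip{\alpha_n(y)\zeta_n}{\alpha_n(z)\zeta_n}-\ip{y\xi_n}{z\xi_n}|&\leq\gamma,\\
|\ip{\alpha_n(x)\alpha_n(y)\zeta_n}{\alpha_n(z)\zeta_n}-\ip{xy\xi_n}{z\xi_n}|&\leq\gamma.
\end{align*}
Let $d$ and $\Lambda$ be given by Lemma~\ref{lem:spread} for the state of $\xi$, $m$ and $\gamma$. Let $V_n=\overline{dH_n}$, and write $\xi=(\xi_n')$ with $\xi_n'\in V_n$ for most $n$. Fix such an $n$ for which the above estimates hold and $\norm{\xi_n-\xi_n'}\leq\gamma$.

The algebra $\overline{dAd}$ acts irreducibly on $V_n$. If $g$ is a unitary of a finite dimensional $V_0\subseteq V_n$, Kaplansky's theorem and the map $\Lambda$ therefore give $x_g\in C_m$ with $\norm{x_g\eta-g\eta}\leq2\gamma$ for all unit vectors $\eta\in V_0$. In particular, for each unit vector $\eta\in V_n$ there is $x_\eta\in C_m$ with $\norm{x_\eta\xi_n-\eta}\leq3\gamma$. For $\eta=\xi_n'$ we take $x_\eta=1$. Set $U_n\eta=\alpha_n(x_\eta)\zeta_n$. For unit vectors $\eta,\eta'\in V_n$ and $x\in C_m$ we get
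\begin{equation}\label{eq:U}
\begin{aligned}
|\ip{U_n\eta}{U_n\eta'}-\ip{\eta}{\eta'}|&\leq7\gamma,\\
|\ip{\alpha_n(x)U_n\eta}{U_n\eta'}-\ip{x\eta}{\eta'}|&\leq7\gamma.
\end{aligned}
\end{equation}
So the hypotheses of Lemma~\ref{lem:linear} hold with constant $9\gamma$ and $y_g=\sigma_n(\alpha_n(x_g))$. We obtain a linear contraction $T_n\colon V_n\to K_n$ within $o(1)$ of $U_n$ on the unit sphere. Extend it by $0$ on $V_n^\perp$.

Let $T=(T_n)$. Since $\Psi(1)=1$, we have $\norm{T\xi-\zeta}=o(1)$. Let $u=(u_n)$ be a unitary in $\cA$, and let $y=(\alpha_n(u_n))\in\cB$. For a unit vector $\eta\in H_\pi$, both $v=d\eta$ and $uv=du\eta$ lie in $\prod_\omega V_n$. By \eqref{eq:U}, $\ip{yTv}{Tuv}=\norm v^2+o(1)$. The vectors $yTv$ and $Tuv$ have norm at most $\norm v$, so they differ by $o(1)$. Thus $\norm{yTd-Tdu}=o(1)$.

Choose a contraction $b\in B$ with $\norm{b\zeta-\zeta}\leq\gamma$, and let $S=bTd$. Then $\norm{S\xi-\zeta}=o(1)$. As $b$ commutes with $y$, also $\norm{Su-\Psi(u)S}=o(1)$. The Russo--Dye theorem in $\cA$ gives $\kappa(S)=o(1)$.
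\end{proof}

The support of $S$ shrinks with $\e$, so we cannot simply take a limit. Instead we correct a given approximate intertwiner using many better ones. Their number is irrelevant, because the constant in Proposition~\ref{prop:distance} does not depend on $N$.

\begin{prop}\label{prop:exact}
Let $\pi$ and $\sigma$ be faithful frames such that every pure vector of $H_\pi$ has a match in $H_\sigma$. Let $0<\e\leq1$. If $T\in\cE(\pi,\sigma)$ is a contraction with $\kappa(T)\leq\e$, there is $T_\infty\in\cE(\pi,\sigma)$ with $\kappa(T_\infty)=0$ and $\norm{T-T_\infty}\leq10\e$.
\end{prop}
\begin{proof}
Let $\gamma=\e/32$. It is enough to find a contraction $T'\in\cE(\pi,\sigma)$ with $\kappa(T')\leq\gamma$ and $\norm{T-T'}\leq9\e$. Iterating then gives a Cauchy sequence whose limit is as required.

Let $\varphi$ be a pure state of $A$. By Lemma~\ref{lem:states}(1), it is induced by a pure vector $\xi$. Proposition~\ref{prop:local} gives a contraction $S_\varphi$ with $\kappa(S_\varphi)\leq\gamma$ and $\norm{S_\varphi\xi}\geq1-\gamma$. For contractions $x\in F_\omega(A)$ we have $\norm{[S_\varphi^*S_\varphi,x]}\leq2\gamma$. By Proposition~\ref{prop:distance}, there is a self-adjoint $h_\varphi\in A$ with $\norm{S_\varphi^*S_\varphi-h_\varphi}\leq9\gamma$. Then $h_\varphi\leq1+9\gamma$ and $\varphi(h_\varphi)\geq1-11\gamma$. Let $e_\varphi=(h_\varphi-1+12\gamma)_+\in A$. We have $\varphi(e_\varphi)>0$ and
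\begin{equation}\label{eq:isometric}
\norm{(1-S_\varphi^*S_\varphi)\eta}\leq21\gamma\norm\eta\quad\text{for all }\eta\in\overline{e_\varphi H_\pi}.
\end{equation}
No pure state vanishes on all the $e_\varphi$, so they generate $A$ as a closed ideal.

Let $\Sigma$ be the upward directed set of finite sums $\sum v_i^*v_i$ with $v_i\in\bigcup_\varphi e_\varphi A$. If $u\in\Sigma$ then $u(1+u)^{-1}\in\Sigma$, as one sees by replacing $v_i$ with $v_i(1+u)^{-1/2}$. These elements form an approximate unit of $A$, since $u\geq kv^*v$ implies $\norm{v(1+u)^{-1}}^2\leq1/k$. Hence there is a column $\mathbf v=(v_1,\dots,v_N)^{\mathrm t}$, with $v_i\in e_{\varphi_i}A$, such that
\[
\norm{\mathbf v}\leq1\qquad\text{and}\qquad\norm{T-T\mathbf v^*\mathbf v}\leq\gamma.
\]
Let $\mathbf S=\operatorname{diag}(S_{\varphi_1},\dots,S_{\varphi_N})$, and consider the contractive row $R=T\mathbf v^*\mathbf S^*$, whose entries lie in $\cE(\sigma,\sigma)$. By \eqref{eq:isometric}, $\norm{T-R\mathbf S\mathbf v}\leq22\gamma$.

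As $\Psi$ is onto, $\norm{yR-R(y\otimes1_N)}\leq\e+\gamma$ for all contractions $y\in F_\omega(B)$. Apply Proposition~\ref{prop:distance} to the square matrix with first row $R$ and all other rows zero. We get a row over $B$ within $4\e+5\gamma$ of $R$. Rescaling it gives a contractive row $\mathbf b$ over $B$ with $\norm{R-\mathbf b}\leq8\e+10\gamma$.

The contraction $T'=\mathbf b\mathbf S\mathbf v$ satisfies $\norm{T-T'}\leq8\e+32\gamma=9\e$. Finally, for $x\in F_\omega(A)$,
\[
T'x-\Psi(x)T'=\mathbf b\,\operatorname{diag}\big(S_{\varphi_i}x-\Psi(x)S_{\varphi_i}\big)\,\mathbf v,
\]
and so $\kappa(T')\leq\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trivial}]
Let $\pi$ be the constant frame given by a faithful irreducible representation of $A$. It is injective on $\tilde A_\omega$. By Propositions~\ref{prop:match} and~\ref{prop:sameframe}, there is a frame $\sigma$ such that every pure vector of $H_\pi$ has a match in $H_\sigma$.

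\begin{claim}
The frame $\sigma$ is faithful.
\end{claim}
\begin{proof}
Suppose that $I=B\cap\ker\sigma$ is nonzero. An approximate unit of $I$ which is quasicentral in $B$, together with the $\e$-test, gives a positive contraction $y\in\cB$ such that $\sigma(y)=0$ and $yb=b$ for $b\in I$. Let $x\in\cA$ be a positive lift of $\Psi^{-1}(y)\neq0$. By matching, $\ip{x\xi}{\xi}=0$ for all pure $\xi\in H_\pi$.

Choose a positive $a\in A$ with $xa\neq0$, and a pure state $\varphi$ of $E=\mathrm C^*(\tilde A,x)$ with $\varphi(xa)>0$. Since $x$ is central in $E$, it is a nonzero scalar in the GNS representation of $\varphi$. Hence $\varphi(x)>0$ and $\varphi$ restricts to a pure state of $A$. By Lemma~\ref{lem:states}(1), $\varphi$ is induced by a vector of $H_\pi$, which is then pure. This is a contradiction.
\end{proof}

We can now apply Proposition~\ref{prop:sameframe} to $\Psi^{-1}$. It shows that every pure vector of $H_\sigma$ has a match in $H_\pi$. Let
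\[
X=\{T\in\cE(\pi,\sigma)\mid\kappa(T)=0\}.
\]
This is a closed $B$--$A$ bimodule. By Proposition~\ref{prop:distance}, $X^*X\subseteq\pi(A)$ and $XX^*\subseteq\sigma(B)$, so the closed spans of these sets are ideals.

If $\xi$ matches $\zeta$, Propositions~\ref{prop:local} and~\ref{prop:exact} with $\e=1/12$ give $T\in X$ with $\norm{T\xi-\zeta}<1$. Then $T\xi\neq0$ and $T^*\zeta\neq0$. By Lemma~\ref{lem:states}(1), every pure state of $A$ or of $B$ is induced by a pure vector, and that vector has a match. So no pure state of $A$ vanishes on $X^*X$, and no pure state of $B$ vanishes on $XX^*$. The two ideals are therefore $\pi(A)$ and $\sigma(B)$, and $\Psi$ is trivial.
\end{proof}

\section{Liftings of product form: existence}\label{S.lift}

A bijection between cofinite subsets of $\N$ induces an automorphism of $F(B)$, which we call a \emph{reindexing}.

\begin{theorem}\label{thm:lift}
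Assume $\OCA$ and $\MA$. If $A$ and $B$ are separable and primitive, every isomorphism $F(A)\to F(B)$ is an isomorphism of product form followed by a reindexing.
\end{theorem}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One direction is Proposition~\ref{prop:stable}. Conversely, suppose that $F(A)\cong F(B)$. By Theorem~\ref{thm:lift} and Lemma~\ref{lem:transfer}, there is an isomorphism $F_\omega(A)\to F_\omega(B)$ of product form. It is trivial by Theorem~\ref{thm:trivial}, and Proposition~\ref{prop:trivial} applies.
\end{proof}

The proof of Theorem~\ref{thm:lift} relies on the following result of De Bondt and Vignati. It is the coordinate fixing case of \cite[Theorem 2.3]{DV}, stated here in terms of representing sequences; see also \cite[Theorem 4.3]{VignatiHigson}.

\begin{theorem}\label{thm:DV}
Assume $\OCA$ and $\MA$. Let $(M_n,d_n)$ and $(N_n,\partial_n)$ be nonempty separable metric spaces of uniformly bounded diameter. Suppose that $\Theta\colon\prod M_n\to\prod N_n$ satisfies, for every infinite $S\subseteq\N$ and all $x,y\in\prod M_n$,
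\[
\lim_{n\in S}d_n(x_n,y_n)=0\quad\Longrightarrow\quad\lim_{n\in S}\partial_n(\Theta(x)_n,\Theta(y)_n)=0.
\]
Then there are maps $h_n\colon M_n\to N_n$ such that $\partial_n(h_n(x_n),\Theta(x)_n)\to0$ for all $x\in\prod M_n$.
\end{theorem}

Together with Corollary~\ref{cor:centre}, this already shows that $\CH$ cannot be omitted from \cite[Theorem 1(2)]{FHRT}.

\begin{corollary}\label{cor:FHRT}
Assume $\OCA$ and $\MA$. If $A\neq\mathbb C$ is separable, unital and primitive, then $F(A)\not\cong A_\infty$.
\end{corollary}
\begin{proof}
Suppose that $A_\infty\cong F(A)$. Both algebras have centre $\ell_\infty/c_0$, by Corollary~\ref{cor:centre}(2). After a reindexing the isomorphism is the identity on the centre (\S\ref{ss.ST}), so by Theorem~\ref{thm:DV} it is induced by maps $h_n\colon\tilde A_1\to\tilde A_1$.

Fix $\e>0$. There is $m$ such that, for $n\geq m$, every $x\in C_m$ is within $\e$ of an element of the range of $h_n$. Otherwise a sequence of counterexamples, completed by zeros, would contradict surjectivity. So every $x\in C_m$ is within $\e$ of almost all terms of some central sequence. In a faithful irreducible representation the weak cluster points of that sequence are scalars, hence $\dist(x,\mathbb C)\leq\e$. It follows that $F(A)=\ell_\infty/c_0$. But $A_\infty$ is not abelian.
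\end{proof}

Theorem~\ref{thm:DV} does not apply directly to a map defined on $F(A)$, because the central sequences do not form a product. We use the technique applied to slowly oscillating functions in \cite[\S4]{VignatiHigson}: cover the domain by products indexed by the functions tending to infinity, and glue the resulting liftings with $\OCA$. Our colouring has an extra clause about initial segments, in the manner of $\OCA_\infty$ (see \cite{Moore}).

Let $\cP=\{f\in\N^\N\mid f(n)\to\infty\}$. A set $\cY\subseteq\cP$ is \emph{coinitial} if for every $f\in\cP$ there is $g\in\cY$ with $g\leq^*f$. No singleton is coinitial. The first assertion below is \cite[Lemma 4.5]{VignatiHigson}.

\begin{lemma}\label{lem:lower}
Assume $\OCA$. Every subset of $\cP$ of size at most $\aleph_1$ has a $\leq^*$-lower bound in $\cP$. Consequently, if a countable union of subsets of $\cP$ is coinitial, so is one of them.
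\end{lemma}
\begin{proof}
For $f\in\cP$ let $\hat f(k)$ be the least $n$ such that $f\geq k$ on $[n,\infty)$. Choose a strictly increasing $h$, with $h(0)=0$, which eventually dominates $\hat f$ for every $f$ in the given set. Then $n\mapsto\max\{k\mid h(k)\leq n\}$ is a lower bound. For the second assertion, if $f_j$ witnesses that $\cY_j$ is not coinitial, then a lower bound of the $f_j$ witnesses the same for $\bigcup\cY_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $\Phi\colon F(A)\to F(B)$ be an isomorphism. By Corollary~\ref{cor:centre}(2) it restricts to an automorphism of $\ell_\infty/c_0$. Composing with a reindexing, we may assume that this is the identity (\S\ref{ss.ST}). We construct the maps $\alpha_n$. The same argument for $\Phi^{-1}$ gives the maps $\beta_n$.

Let $Y$ be the separable metric space $(\tilde B_1,\rho)$. For every central sequence $x$ in $\tilde A_1$, fix a central sequence $\Theta(x)$ in $Y$ representing the image of its class under $\Phi$. Let $Q\subseteq\tilde A_1$ be a countable norm dense set containing $0$, and let $Q_m=Q\cap C_m$, with the norm metric. The set of central sequences in $Q$ is
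\[
\bigcup_{f\in\cP}\prod_nQ_{f(n)}.
\]
Since $\Phi$ fixes the central projection associated with each $S\subseteq\N$, Theorem~\ref{thm:DV} applies to $\Theta$ on each of these products. For $f\in\cP$ we get maps $\alpha_n^f\colon Q_{f(n)}\to Y$ such that $\rho(\alpha_n^f(x_n),\Theta(x)_n)\to0$ whenever $x_n\in Q_{f(n)}$ for all large $n$. Extend them by $0$ to $Q$. For $f,g\in\cP$ we have
\begin{equation}\label{eq:coherent}
\lim_n\ \sup\{\rho(\alpha_n^f(x),\alpha_n^g(x))\mid x\in Q_{f(n)}\cap Q_{g(n)}\}=0,
\end{equation}
as one sees by testing on a sequence which nearly attains the suprema.

A sequence of maps $\alpha_n\colon Q\to Y$ is an \emph{$\e$-lifting} if $\limsup_n\rho(\alpha_n(x_n),\Theta(x)_n)\leq\e$ for every central sequence $x$ in $Q$. Fix $\e>0$. Put $\{f,g\}\in K_0$ if there are $n$ and $x\in Q_{f(n)}\cap Q_{g(n)}$ such that
\[
f\restriction n\neq g\restriction n\qquad\text{and}\qquad\rho(\alpha_n^f(x),\alpha_n^g(x))>\e.
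\]
This colouring is open when $f\in\cP$ is identified with the point $(f,\alpha^f)$ of the separable metrizable space $\N^\N\times Y^{\N\times Q}$.

\begin{claim}
Every $K_0$-homogeneous set is countable.
\end{claim}
\begin{proof}
Let $\mathcal H\subseteq\cP$ have size $\aleph_1$, and let $g$ be a lower bound for it. By \eqref{eq:coherent}, for each $f\in\mathcal H$ there is $n_f$ such that, for all $n\geq n_f$, we have $g(n)\leq f(n)$ and $\rho(\alpha_n^f(x),\alpha_n^g(x))\leq\e/2$ on $Q_{f(n)}$. Choose distinct $f,f'\in\mathcal H$ with $n_f=n_{f'}$ and $f\restriction n_f=f'\restriction n_f$. If $f\restriction n\neq f'\restriction n$ then $n>n_f$, so the triangle inequality shows that $\{f,f'\}\notin K_0$.
\end{proof}

\begin{claim}\label{claim:approx}
There is an $\e$-lifting.
\end{claim}
\begin{proof}
By $\OCA$ and Lemma~\ref{lem:lower}, there is a coinitial $K_1$-homogeneous set $\cY$. For a finite sequence $t$ of natural numbers, let $\cY_t$ consist of the elements of $\cY$ extending $t$. There are incomparable $t$ and $t'$ such that $\cY_t$ and $\cY_{t'}$ are coinitial. Otherwise $\cY$ would be covered by a singleton and the countably many sets $\cY_t$ which are not coinitial, contradicting Lemma~\ref{lem:lower}.

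For $x\in Q$, let $\alpha_n(x)=\alpha_n^f(x)$ for some $f\in\cY_t$ with $x\in Q_{f(n)}$. If there is no such $f$, let $\alpha_n(x)=0$. Now let $(x_n)$ be a central sequence in $Q$. Since $\cY_t$ is coinitial, $\alpha_n(x_n)$ is defined by the first clause for all large $n$. Since $\cY_{t'}$ is coinitial, there is $g\in\cY_{t'}$ with $x_n\in Q_{g(n)}$ for all large $n$. Once $n$ exceeds the lengths of $t$ and $t'$, we have $f\restriction n\neq g\restriction n$ for every $f\in\cY_t$. By homogeneity, $\rho(\alpha_n(x_n),\alpha_n^g(x_n))\leq\e$ for all large $n$.
\end{proof}

For each $k\geq0$, Claim~\ref{claim:approx} gives a $2^{-k}$-lifting $(\alpha_n^{(k)})_n$. There are $0=m_0<m_1<\cdots$ such that, for $k\geq1$,
\[
\rho(\alpha_n^{(k)}(x),\alpha_n^{(k-1)}(x))\leq2^{2-k}\quad\text{whenever }n\geq m_k\text{ and }x\in Q_{m_k}.
\]
Indeed, if no $m_k$ worked, a sequence of counterexamples completed by zeros would be central. This is impossible because $2^{-k}+2^{1-k}<2^{2-k}$.

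For $x\in Q$ let $k(n,x)$ be the largest $k$ such that $n\geq m_k$ and $x\in Q_{m_k}$, and set $\alpha_n(x)=\alpha_n^{(k(n,x))}(x)$. If $k\leq k(n,x)$, summing the above estimates gives $\rho(\alpha_n(x),\alpha_n^{(k)}(x))\leq2^{2-k}$. For a central sequence $(x_n)$ in $Q$ we have $k(n,x_n)\to\infty$. Therefore $(\alpha_n)$ is a $0$-lifting.

Finally, for $x\in\tilde A_1\setminus Q$ let $\alpha_n(x)=\alpha_n(x')$, where $x'\in Q$ and $\norm{x-x'}\leq2^{-n}$. Such a perturbation does not change the class of a central sequence. So $\rho(\alpha_n(x_n),\Theta(x)_n)\to0$ for every central sequence $x$ in $\tilde A_1$, as Definition~\ref{def:product} requires.
\end{proof}

\end{document}
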